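\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxruled,lined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Fault tolerant labels for roundtrip and single source\\ distances in directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that approximate distances in a directed graph, and with them its strongly connected
components, can be recovered after failures from short labels. Every vertex and edge receives a
label, and a query sees only the labels of the queried vertices and of the at most $k$ failed
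vertices or edges. For every fixed $k$, and graphs with $n$ vertices and integer weights up to $W$,
we give two deterministic schemes. Labels of $n^{1/r}\polylog(nW)$ bits give the roundtrip distance
between any two vertices within a factor $O(r^2)$. In particular, polylogarithmic labels decide
strong connectivity. For every fixed $\eps>0$, labels of $\polylog(nW)$ bits give the distance from
a fixed source within a factor $1+\eps$. The second result was known for one failure, and we know of
no earlier version of the first.

Both results rest on an induction that removes one failure at a time. We arrange for a failure to lie
on a path of zero weight, and cut the path at all positions that agree with the failure in a few
bits. Shortest paths are restarted where they meet a cut, and a scheduling argument keeps the errors
of these restarts from adding up.
\end{abstract}

\section{Introduction}

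Let $G=(V,E)$ be a directed graph with $n$ vertices and $m$ edges, and let $F$ be a set of at most
$k$ failed vertices or edges. Baswana, Choudhary and Roditty~\cite{BCR19} built a data structure of
size $O(2^kn^2)$ from which the strongly connected components (SCCs) of $G\setminus F$ can be listed
in $O(2^kn\log^2 n)$ time. Much more is known for undirected graphs. There, connectivity after
failures, and even approximate distances, can be read from short \emph{labels} attached to the two
queried vertices and to the failed elements, with no access to the
graph~\cite{DP21,PPP24,HLRS26,Long26}. This paper asks whether the same is possible in directed
graphs.

Labels for the distances between all ordered pairs need $\Omega(n)$ bits, for any stretch and with no
failures, because they determine an arbitrary bipartite graph. Two kinds of query escape this bound.
One fixes the source. The other asks for the \emph{roundtrip distance}
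$\rho(u,v)=\dist(u,v)+\dist(v,u)$. This is the quantitative form of strong connectivity: it is finite
exactly when $u$ and $v$ lie in one SCC. We handle both, for every fixed number of failures. Edge
weights are integers in $\{1,\ldots,W\}$. Our main theorem is the following.

\begin{theorem}\label{T-round}
Fix $k\ge1$. For every integer $r\ge1$, the vertices and edges of $G$ can be given labels of
$n^{1/r}(\log nW)^{O_k(1)}$ bits with the following property. From the labels of two vertices $u,v$
and of a set $F$ of at most $k$ vertices or edges, one can compute a number between
$\rho_{G\setminus F}(u,v)$ and $O(r^2)\cdot\rho_{G\setminus F}(u,v)$. The constant in $O(r^2)$ does
not depend on $k$. The query time obeys the same bound as the label length, and the labels are
computed deterministically in $n^{O(k)}(\log W)^{O_k(1)}$ time.
\end{theorem}

Taking $r=\lceil\log n\rceil$ gives polylogarithmic labels with stretch $O(\log^2n)$. Even if we
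only ask whether the answer is finite, this solves the problem of~\cite{BCR19} in a much more
restrictive model.

\begin{corollary}\label{C-scc}
For every fixed $k$ there are labels of $\polylog(n)$ bits such that the labels of $u$, $v$ and $F$
determine, in $\polylog(n)$ time, whether $u$ and $v$ are strongly connected in $G\setminus F$. Given
all vertex labels and the labels of $F$, the SCCs of $G\setminus F$ can be listed in
$n\cdot\polylog(n)$ time.
\end{corollary}

Most of the work goes into the single source problem, where the stretch can be arbitrarily close to
one.

\begin{theorem}\label{T-single}
Let $s\in V$, $k\ge1$ and $0<\eps\le1$, and allow edges of weight zero. There are labels of
$\Lambda=(\log nW)^{2^{O(k)}/\eps}$ bits such that, from the labels of a vertex $v$ and of a set $F$
of at most $k$ vertices or edges, one can compute in time $\Lambda$ a number between
$\dist_{G\setminus F}(s,v)$ and $(1+\eps)\dist_{G\setminus F}(s,v)$. The labels are computed
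deterministically in $O((n+m)^2\Lambda)$ time.
\end{theorem}

Approximation is necessary in both theorems. For exact distances from a source, the graphs of Parter
and Peleg~\cite{PP13} force labels of polynomial length already with one failure. For all pairs,
labels of $n^{1/r}\polylog(n)$ bits need stretch $\Omega(r)$ for constant $r$, even in undirected
graphs without failures~\cite{TZ05}. We do not close the gap between $r$ and $r^2$. Our exponents are
also large, so the theorems are meant for constant $k$ and $\eps$. An exponential dependence on $k$
is unavoidable for a single source (see the remark after Lemma~\ref{L-isolate}), but ours is doubly
exponential.

\subsection{An overview of our result}

We prove Theorem~\ref{T-single} by induction on $k$, for a more general problem. There are many
sources, each with a \emph{key}, and the query names a threshold that switches on the sources with
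small keys. The step of the induction is the following restricted problem.

\medskip
\noindent\emph{Estimate distances in $G\setminus F$ when $F$ meets a given path, the spine, all of
whose edges have weight zero.}
\medskip

To get rid of the first failed vertex of the spine, we cut the spine at all positions that agree with
it in a few chosen bits. There are only polylogarithmically many ways to cut, so every vertex can
store its label for each of them, and each leaves an instance with $k-1$ failures. A shortest path
may use a cut vertex, and then we restart it there. For this purpose the spine after the failure is
divided into $O(\log n)$ \emph{rings} of growing length. The failed vertex stores the labels of the
first vertex of each ring, and thresholds let us use a whole ring as a source. A restart rounds the
distance up to that of the first vertex of the ring. A shortest path can run backwards through all
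the rings, so these errors could add up to a constant factor. However, we are free to leave any $L$
rings uncut at each restart. We show how to choose them so that the total relative error is $k/L$.

To find a spine, we take heavy paths in a shortest path tree and reduce the weights by the distances
in the tree. The difficulty is that the tree depends on the threshold. We show that for each vertex
only a few intervals of thresholds matter, and that all relevant failures have one such interval in
common.

For Theorem~\ref{T-round} we build a hierarchy of terminals in which $k$ failures pull only a few
terminals away from their neighbors. A vertex that reaches many terminals, and is reached from many,
is close to an unharmed terminal in each direction. For the remaining vertices, we show that a short
cycle through them contains a terminal from a short list prepared in advance. Both situations are
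detected by Theorem~\ref{T-single}.

\subsection{Related work}

Georgiadis, Italiano and Parotsidis~\cite{GIP20} gave a linear size structure for SCCs under one
failure. For $k$ failures, van den Brand and Saranurak~\cite{BS19} answer reachability queries in
time polynomial in $k$ with $O(n^2\log n)$ space. Hoppenworth, Saranurak and Wang~\cite{HSW25} found
a subgraph with $O(k4^kn\log n)$ edges that preserves the SCCs. Recently, Anand, Saranurak and
Wang~\cite{ASW26} gave a randomized oracle with $n^{1+o(1)}$ space that decides in $n^{o(1)}$ time
whether the whole graph is still strongly connected after a constant number of edge failures. These
are centralized structures. The last query reduces to Corollary~\ref{C-scc} applied to the two ends
of each failed edge.

For a single source in a directed graph, Choudhary~\cite{Cho16} gave reachability labels of
$O(\log^3n)$ bits for two failures. Baswana, Choudhary, Hussain and Roditty~\cite{BCHR20} gave labels
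for $(1+\eps)$-approximate distances under one failure, and this is the result closest to
Theorem~\ref{T-single}. Das and Gupta~\cite{DG26} study approximate single source oracles for two
failures. In planar directed graphs, labels for all pairs are known under one failure~\cite{BCGMW25}.
Roundtrip distances without failures were studied by Cowen and Wagner~\cite{CW04} and by Roditty,
Thorup and Zwick~\cite{RTZ08}.

Several of our ingredients come from earlier work. Heavy paths~\cite{ST83}, and the question of which
position of a path reaches a given vertex, are central to~\cite{BCR19}. Halving a range of thresholds
until a distance stops changing is used for offline incremental shortest paths~\cite{GK25}.
Section~\ref{S-round} follows the plan of~\cite{HSW25}, who combine a hierarchy of well connected
terminals with the anti-isolation lemma of~\cite{PW18}. We need versions of both that respect
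distances. Our version of the hierarchy is in the spirit of length-constrained
expanders~\cite{HRG22}, which are the basis of recent distance labels for undirected
graphs~\cite{HLRS26}.

\subsection{Organization of the paper}

Section~\ref{S-prelim} sets up notation and the general problem. Section~\ref{S-spine} solves the
restricted problem, and Section~\ref{S-main} proves Theorem~\ref{T-single}. Section~\ref{S-round}
proves Theorem~\ref{T-round} and Corollary~\ref{C-scc}.

\section{Preliminaries}\label{S-prelim}

We assume that $G$ is simple and $n\ge4$. Logarithms are to base 2. We use the following notation.
\begin{itemize}
\item $H(A)$: the subgraph of $H$ induced by the vertex set $A$.
\item $H\setminus F$: the graph $H$ with the elements of $F$ deleted.
\item $\dist_H(u,v)$: the distance from $u$ to $v$ in $H$. It is infinite if $u$ or $v$ is absent.
\item $\rho_H(u,v)$: the roundtrip distance $\dist_H(u,v)+\dist_H(v,u)$.
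\item $h$: the number $\lceil\log n\rceil$.
\end{itemize}
From now on only vertices fail. To handle edges, subdivide each edge of weight $w$ into edges of
weights $w$ and $0$, and give it the label of the new vertex. This raises the number of vertices to
$n+m\le n^2$.

\begin{definition}
A \emph{keyed graph} $H$ is a directed graph on at most $n$ vertices with nonnegative integer
weights, together with a set of \emph{entries} $(u,\kappa,c)$. Here $u$ is a vertex,
$\kappa\in\{0,\ldots,2^h-1\}$ is a \emph{key}, and $c\ge0$ is an integer \emph{cost}. The graph is
\emph{$M$-bounded} if all weights and costs are at most $M$.

For a \emph{threshold} $\theta\in\{0,\ldots,2^h-1\}$, a \emph{$\theta$-route} to $v$ is an entry
$(u,\kappa,c)$ with $\kappa\le\theta$ followed by a walk from $u$ to $v$. Its cost is $c$ plus the
length of the walk. We write $d^F_\theta(v)$ for the least cost of a $\theta$-route to $v$ that
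avoids $F$, and $d_\theta(v)$ for $d_\theta^\emptyset(v)$.
\end{definition}

\begin{definition}
A \emph{$(k,\alpha)$-scheme} for $H$ assigns labels to its vertices. From $\theta$ and the labels of
a vertex $v$ and of a set $F$ of at most $k$ vertices, a fixed decoder computes an \emph{estimate}
between $d_\theta^F(v)$ and $\alpha\,d_\theta^F(v)$. The \emph{size} of the scheme is the largest of
the label length, the decoding time and $\log(nM)$.
\end{definition}

Every label contains the name of its vertex, and every decoder returns $\infty$ at once if $v\in F$.
A source $s$ is modeled by the single entry $(s,0,0)$. Several such entries give distances from a set
of vertices, and reversing the graph gives distances to it. Throughout Sections~\ref{S-spine}
and~\ref{S-main}, $\eta\in(0,1]$ is an accuracy parameter.

\subsection{Heavy paths and sparse covers}

In a rooted forest, call the edge from each inner vertex to one child with a largest subtree
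\emph{heavy}, and all other edges \emph{light}. The heavy edges partition the vertices into
\emph{heavy paths}~\cite{ST83}. The \emph{level} of a vertex is the number of light edges between it
and its root. Levels are at most $\log n$ and are constant on a heavy path, and every vertex above a
heavy path has a smaller level.

In Section~\ref{S-round} we also use the sparse covers of Awerbuch and Peleg.

\begin{theorem}[\cite{AP90}]\label{T-cover}
Let $\rho$ be a metric on at most $n$ points, with the value $\infty$ allowed. Given an integer
$r\ge1$ and $\Delta>0$, one can compute in polynomial time a family of \emph{clusters} such that
every ball of radius $\Delta$ lies in a cluster, every cluster has diameter at most $4r\Delta$, and
every point lies in $O(rn^{1/r})$ clusters.
\end{theorem}

\section{Distances when a given path contains a failure}\label{S-spine}

Let $k\ge1$. In this section we assume that every $M$-bounded keyed graph has a
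$(k-1,\alpha)$-scheme of size $\Lambda$, and we use it to answer special queries with $k$ failures.

\begin{definition}
A \emph{spine} of a keyed graph $H$ is a path $x_0,\ldots,x_{N-1}$ whose edges have weight zero,
together with an entry $(x_0,0,c_0)$. A query $(v,F,\theta)$ is a \emph{spine query} if $F$ contains
a vertex of the spine and $d_\theta(x_p)\ge c_0$ for all $p$.
\end{definition}

We write the positions $0,\ldots,N-1$ as $h$-bit numbers, and identify them with the vertices of the
spine. Let $e$ be a position. For each bit $j$ in which $e$ has a 0, the \emph{ring} $A_j$ of $e$
consists of the positions that agree with $e$ in all bits above $j$ and have a 1 in bit $j$. Empty
rings are ignored. The rings are intervals, and they partition the positions after $e$. Let $a_j$ and
$z_j$ be the first and last vertices of $A_j$.

Put $L=\lfloor k/\eta\rfloor$. A \emph{pattern} prescribes the values of at most $L+2k+1$ bits, so
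there are $h^{O(k/\eta)}$ patterns. For a pattern, let $X$ be the set of spine vertices that match
it, and let $H_X$ be the graph $H$ without the edges that enter $X$. We turn $H_X$ into $h+2$ keyed
graphs by choosing different sets of entries.
\begin{itemize}
\item $H_X^{\mathrm{old}}$ has the entries of $H$ at vertices outside $X$.
\item $H_X^{\mathrm{all}}$ has the entries $(x_p,p,0)$ for all positions $p$.
\item $H_X^{j}$, for each bit $j$, has the entries $(x_p,p,0)$ for the positions $p$ with a 1 in
bit $j$.
\end{itemize}
We build a $(k-1,\alpha)$-scheme for each of these graphs, for all patterns. The label of a vertex
contains $N$, $c_0$ and its labels in all these schemes. The label of a spine vertex also contains
its position and, for each of its rings, the labels of the first vertex of that ring in all these
schemes.

Consider a spine query $(v,F,\theta)$, and write $D(w)=d^F_\theta(w)$. From now on $e$ is the first
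failed position, and the rings are those of $e$. A ring is \emph{clean} if it contains no failed
vertex. The decoder is Algorithm~\ref{A-spine}. All the labels that it needs are stored at $v$ and
at $F$.

\begin{algorithm}[ht]
$T\gets\{v\}\cup\{a_j: A_j\text{ is clean}\}$\;
$Q\gets$ the graph with vertex set $T\cup\{o\}$ and no edges, where $o$ is a new vertex\;
\ForEach{pattern that $e$ matches, and each $w\in T$}{
  take all estimates below with target $w$ and failures $F\setminus\{x_e\}$\;
  add $(o,w)$, weighted by the estimate in $H_X^{\mathrm{old}}$ at threshold $\theta$\;\label{l-old}
  if $e>0$, add $(o,w)$, weighted by $c_0$ plus the estimate in $H_X^{\mathrm{all}}$ at threshold
  $e-1$\;\label{l-all}
  for each clean ring $A_j$, add $(a_j,w)$, weighted by the estimate in $H_X^j$ at threshold
  $\max A_j$\;\label{l-ring}
}
Return the distance from $o$ to $v$ in $Q$\;
\caption{Spine-Query$(v,F,\theta)$}\label{A-spine}
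\end{algorithm}

\subsection{Proof of correctness}

For $w\in T$, let $U(w)$ be the distance from $o$ to $w$ in $Q$. We first show that the decoder never
underestimates.

\begin{lemma}\label{L-lower}
$U(v)\ge D(v)$.
\end{lemma}
\begin{proof}
In each of the three kinds of query, $x_e$ has no incoming edge and no entry whose key is at most the
threshold. The other failures are passed to the smaller scheme. So each estimate is at least the cost
of a route whose walk lies in $H\setminus F$. An edge from line~\ref{l-old} therefore weighs at least
$D(w)$. The spine is intact before $e$, so $D(x_p)\le c_0$ for $p<e$, and the same holds for an edge
from line~\ref{l-all}.

Consider line~\ref{l-ring}. All positions from $e$ to $\max A_j$ agree with $e$ above bit $j$. Hence
an entry $(x_p,p,0)$ of $H_X^j$ with $p\le\max A_j$ has $p<e$ or $p\in A_j$. In the first case
$D(x_p)\le c_0\le D(a_j)$, since this is a spine query. In the second case $D(x_p)\le D(a_j)$, since
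the ring is clean. Thus $D(w)$ is at most $D(a_j)$ plus the weight of the edge. The lemma follows by
summing along a path of $Q$.
\end{proof}

For the upper bound, assume $D(v)<\infty$. As a thought experiment, run Dijkstra's algorithm in
$H\setminus F$ from the entries with key at most $\theta$, until $v$ is settled. Break ties as
follows: right after $x_p$ is settled, settle $x_{p+1}$ if it is neither failed nor already settled.
This is allowed because the edge between them has weight zero. Every settled vertex has a cheapest
route whose other vertices were settled before it.

Call a clean ring $A_j$ \emph{open at} a settled vertex $w$ if it contains $w$ or a vertex settled
before $w$, but $a_j$ was not settled before $w$. If $A_j$ is clean and $a_j$ is settled, its
\emph{drop} is $g_j=D(a_j)-D(z_j)$. The drop bounds the error of a restart inside the ring.

We pay for the drops with a clock that starts at zero. Let $\mu(w)$ be its value when $w$ is settled.
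A clean ring $A_j$ becomes \emph{pending} when $a_j$ is settled, and stays pending until the clock
reaches $\mu(a_j)+g_j$. After settling a vertex, we advance the clock by the least amount that leaves
at most $L$ rings pending.

\begin{lemma}\label{L-clock}
At most $k+2$ rings are open at any vertex $w$. Moreover, $\mu(v)\le\eta D(v)$.
\end{lemma}
\begin{proof}
The failures split the positions after $e$ into at most $k$ \emph{segments} without failures, and
each clean ring lies in one segment. By the rule for ties, the vertices settled up to and including
$w$ form a suffix of every segment, apart from at most one extra interval that ends at $w$. This
makes at most $k+1$ intervals. An open ring either has $a_j=w$, or has $a_j$ unsettled and so
contains the first vertex of one of these intervals. This proves the first claim.

Whenever the clock advances, at least $L+1$ rings are pending. Ring $A_j$ is pending for at most
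$g_j$ units of clock time. Hence $(L+1)\mu(v)\le\sum g_j$, where the sum is over the clean rings with
$a_j$ settled before $v$. The function $D$ does not increase along a segment, and $D(a_j)\le D(v)$
for these rings. So their drops within one segment add up to at most $D(v)$. Therefore
$\mu(v)\le kD(v)/(L+1)\le\eta D(v)$.
\end{proof}

\begin{lemma}\label{L-upper}
Every settled vertex $w\in T$ satisfies $U(w)\le\alpha\,(D(w)+\mu(w))$.
\end{lemma}
\begin{proof}
We use induction on the order of settling. Let $J$ be the set of indices of the rings that are not
clean, are open at $w$, or are pending when $w$ is settled. By Lemma~\ref{L-clock},
$|J|\le(k-1)+(k+2)+L$. Take the pattern that prescribes the bits of $e$ on $J$. Then $X$ is disjoint
from $A_j$ for all $j\in J$.

Take a cheapest route to $w$ whose other vertices were settled earlier. If it avoids $X$, then it is
a route of $H_X^{\mathrm{old}}$, and line~\ref{l-old} gives $U(w)\le\alpha D(w)$. Otherwise let $x$
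be its last vertex in $X$. The part after $x$ is a walk of $H_X$ of length $D(w)-D(x)$. If $x$ comes
before $e$, then $D(x)\ge c_0$, and line~\ref{l-all} gives
$U(w)\le c_0+\alpha(D(w)-c_0)\le\alpha D(w)$.

In the remaining case $x\in A_j$ for some $j\notin J$. This ring is clean and not open, so $a_j$ was
settled before $w$. It is not pending, so $\mu(w)\ge\mu(a_j)+g_j$. Also
$D(x)\ge D(z_j)=D(a_j)-g_j$. The vertex $x$ has an entry in $H^j_X$ with key at most $\max A_j$, so
line~\ref{l-ring} and induction give
\[
U(w)\le\alpha\big(D(a_j)+\mu(a_j)\big)+\alpha\big(D(w)-D(a_j)+g_j\big)
\le\alpha\big(D(w)+\mu(w)\big).\qedhere
\]
\end{proof}

A label consists of $h^{O(k/\eta)}$ smaller labels, and the decoder makes $h^{O(k/\eta)}$ smaller
queries. The three lemmas thus yield the following.

\begin{theorem}\label{T-spine}
Suppose that every $M$-bounded keyed graph has a $(k-1,\alpha)$-scheme of size $\Lambda$. Then every
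$M$-bounded keyed graph with a spine has labels that answer all spine queries within a factor
$(1+\eta)\alpha$, with length and decoding time $h^{O(k/\eta)}\Lambda$.
\end{theorem}

\section{Main algorithm for a single source}\label{S-main}

We now reduce an arbitrary query in an $M$-bounded keyed graph $H$ to spine queries. Finite values
of $d^F_\theta$ are at most $nM$. A \emph{scale} is either zero or a power of two up to $2nM$. We
build separate labels for each scale $\Delta$. Each scale returns an upper bound on $d_\theta^F(v)$,
and the decoder outputs the smallest of them. Fix $\Delta$ and put $\delta=\lfloor\eta\Delta\rfloor$.

An \emph{interval} is a set of thresholds of the form $\{i2^j,\ldots,(i+1)2^j-1\}$. Each interval $I$
other than the full one is a half of its \emph{parent} $\hat I$. Note that $d_\theta(y)$ does not
increase with $\theta$.

\begin{definition}
A vertex $y$ is \emph{steady} on $I$ if $d_{\min I}(y)\le\Delta$ and
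$d_{\min I}(y)\le d_{\max I}(y)+\delta$. It is \emph{far} on $I$ if $d_{\max I}(y)>\Delta$. Otherwise
it is \emph{moving} on $I$. Let $V_I$ be the set of vertices that are moving on $\hat I$. For the
full interval, let $V_I$ be the set of all vertices.
\end{definition}

For each interval $I$, fix a forest of cheapest $(\min I)$-routes in $H$. Let $T_I$ be its
restriction to the vertices that are steady on $I$.

\begin{lemma}\label{L-steady}
\begin{enumerate}
\item[(a)] Every vertex lies in $O(h/\eta)$ of the sets $V_I$.
\item[(b)] If $y$ is steady on $I$, then so are its ancestors in the forest of $I$. Hence $T_I$
contains a route to $y$ of cost $d_{\min I}(y)$.
\item[(c)] If $y$ is steady on $I$ and on no larger interval containing $I$, then $y\in V_I$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Consider the intervals of one length on which $y$ is moving, from left to right. Each has
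$d_{\max I}(y)\le\Delta$, so only the first can have $d_{\min I}(y)>\Delta$. On each of the others,
$d_\theta(y)$ falls by at least $\delta+1>\eta\Delta$ while staying in $[0,\Delta]$. So there are at
most $1+1/\eta$ such intervals of each length.

(b) Let $u$ be an ancestor of $y$ at distance $\lambda$ in the forest. Then
$d_{\min I}(u)=d_{\min I}(y)-\lambda$ and $d_{\max I}(u)\ge d_{\max I}(y)-\lambda$.

(c) The vertex is not steady on $\hat I$. It is not far on $\hat I$ either, since
$d_{\max\hat I}(y)\le d_{\min I}(y)\le\Delta$.
\end{proof}

Decompose $T_I$ into heavy paths, and put $\phi_I(y)=\min\{d_{\min I}(y),\Delta\}$. For each level
$\ell$ we define a keyed graph $H_{I,\ell}$ on the vertex set $V_I$. Below, $\phi=\phi_I$.
\begin{itemize}
\item An edge $(u,y)$ of $H(V_I)$ with weight $w$ gets the weight $w+\phi(u)-\phi(y)$.
\item An entry $(y,\kappa,c)$ of $H$ with $y\in V_I$ becomes $(y,\kappa,c+\delta+\Delta-\phi(y))$.
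\item An edge $(u,y)$ of weight $w$, where $u$ is steady on $\hat I$ and $y\in V_I$, gives the entry
$(y,0,d_{\min\hat I}(u)+w+\delta+\Delta-\phi(y))$.
\item List the heavy paths of level $\ell$ one after another, each from top to bottom, and keep only
the vertices of $V_I$. Call the result $x_0,\ldots,x_{N-1}$. Add the edges $(x_{p-1},x_p)$ with
weight zero and the entry $(x_0,0,\Delta)$. This is the spine. If $N=0$, the graph is not built.
\end{itemize}
All weights and costs are nonnegative, and $H_{I,\ell}$ is $7nM$-bounded.

For each $I$ with $y\in V_I$, the label of $y$ contains $I$ and $\phi_I(y)$. It records whether $y$
is steady on $I$, and if so its level in $T_I$. If $k\ge1$, it also contains the labels of $y$ given
by Theorem~\ref{T-spine} for all the graphs $H_{I,\ell}$.

Given a query, let $I_y$ be the largest interval containing $\theta$ on which $y$ is steady, if there
is one. By Lemma~\ref{L-steady}(c), it can be read from the label of $y$. The decoder for the scale
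$\Delta$ is Algorithm~\ref{A-main}.

\begin{algorithm}[ht]
$I\gets$ the largest of the intervals $I_f$ for $f\in F$, or $\emptyset$ if none exists\;
\lIf{$I_v$ exists and is strictly larger than $I$}{return $\phi_{I_v}(v)$}\label{l-direct}
\lIf{$I=\emptyset$ or $v\notin V_I$}{return $\infty$}\label{l-inf}
$\ell\gets$ the least level in $T_I$ of a vertex of $F$ that is steady on $I$\;
$\hat D\gets$ Spine-Query$(v,F\cap V_I,\theta)$ in $H_{I,\ell}$\;\label{l-spine}
Return $\hat D+\phi_I(v)-\Delta$\;
\caption{Query$(v,F,\theta)$ at scale $\Delta$}\label{A-main}
\end{algorithm}

\begin{lemma}\label{L-direct}
If line~\ref{l-direct} returns, its value lies between $d^F_\theta(v)$ and $d^F_\theta(v)+\delta$.
If $d^F_\theta(v)\le\Delta$, then line~\ref{l-inf} does not return.
\end{lemma}
\begin{proof}
In line~\ref{l-direct} no failure is steady on $I_v$. So the route to $v$ in $T_{I_v}$ avoids $F$. It
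is a $\theta$-route, and its cost is $\phi_{I_v}(v)\le d_\theta(v)+\delta\le d^F_\theta(v)+\delta$.

If $d^F_\theta(v)\le\Delta$, then $v$ is steady on $\{\theta\}$, so $I_v$ exists. If
line~\ref{l-direct} does not return, then $I_v\subseteq I$. Now $v$ is neither steady nor far on
$\hat I$, or $I$ is the full interval. In both cases $v\in V_I$.
\end{proof}

\begin{lemma}\label{L-reduce}
Suppose that line~\ref{l-spine} is reached. Let $D(v)$ be the least cost of a $\theta$-route to $v$
in $H_{I,\ell}$ that avoids $F$, and write $\phi=\phi_I$.
\begin{enumerate}
\item[(a)] The query in line~\ref{l-spine} is a spine query.
\item[(b)] $d^F_\theta(v)\le D(v)+\phi(v)-\Delta$.
\item[(c)] If $d^F_\theta(v)\le\Delta$, then $D(v)+\phi(v)-\Delta\le d^F_\theta(v)+2\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the choice of $I$, no failure is steady on $\hat I$, and every failure in $T_I$ lies in $V_I$. By
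the choice of $\ell$, no failure in $T_I$ has level less than $\ell$, and the spine contains a
failure.

(a) Take a $\theta$-route of $H_{I,\ell}$ that reaches the spine, and stop it at its first spine
vertex $x$. If it starts with the entry of the spine, it costs at least $\Delta$. Otherwise the terms
in $\phi$ telescope, and it costs $C+\delta+\Delta-\phi(x)$, where $C$ is the cost of a
$\theta$-route to $x$ in $H$. Since $x$ is steady on $I$, we have
$C\ge d_{\max I}(x)\ge\phi(x)-\delta$. So the route again costs at least $\Delta$. As weights are
nonnegative, every $\theta$-route to a spine vertex costs at least $\Delta$.

(b) We show by induction along a $\theta$-route of $H_{I,\ell}$ avoiding $F$ that, if it reaches $y$
with cost $C$, then $d^F_\theta(y)\le C+\phi(y)-\Delta$. This is immediate for the entries and edges
taken from $H$. It holds for an entry created from an edge $(u,y)$, because the route to $u$ in
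$T_{\hat I}$ is a $\theta$-route that avoids $F$.

It remains to consider the entry and the edges of the spine. Suppose that $y=x_p$ is the first kept
vertex of its heavy path. Each of its proper ancestors in $T_I$ has level less than $\ell$ or lies
outside $V_I$, so none of them has failed. Hence $d^F_\theta(y)\le\phi(y)$, and $C\ge\Delta$ by (a).
Otherwise $x_{p-1}$ and $x_p$ lie on one heavy path. The part between them has length
$\phi(x_p)-\phi(x_{p-1})$. Its inner vertices lie outside $V_I$, so none of them has failed, and the
bound passes from $x_{p-1}$ to $x_p$.

(c) Take a cheapest $\theta$-route to $v$ in $H$ that avoids $F$. If it stays in $V_I$, then it costs
$d^F_\theta(v)+\delta+\Delta-\phi(v)$ in $H_{I,\ell}$. Otherwise let $u$ be its last vertex outside
$V_I$. Since $d_\theta(u)\le\Delta$, the vertex $u$ is not far on $\hat I$, so it is steady on
$\hat I$. Thus $d_{\min\hat I}(u)\le d^F_\theta(u)+\delta$. Start with the entry created from the
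edge by which the route leaves $u$, and follow the rest of the route. This costs at most
$d^F_\theta(v)+2\delta+\Delta-\phi(v)$.
\end{proof}

\subsection{Analysis of stretch, label length and time}

\begin{theorem}\label{T-keyed}
For every $k\ge0$, every $M$-bounded keyed graph has a $(k,1+3\cdot14^k\eta)$-scheme of size
$h^{O((k+1)^2/\eta)}(\log nM)^{O(k+1)}$.
\end{theorem}
\begin{proof}
Let $1+\eps_k$ be the stretch of the construction for $k$ failures. By Lemmas~\ref{L-direct}
and~\ref{L-reduce}(b), no scale returns less than $d=d^F_\theta(v)$. Suppose that $d$ is finite, and
consider a scale with $d\le\Delta\le2d$, so that $\delta\le2\eta d$. If line~\ref{l-direct} returns,
the value is at most $(1+2\eta)d$. For $k=0$ this is the only case, so $\eps_0\le2\eta$.

Otherwise Lemma~\ref{L-reduce}(c) gives $D(v)\le d+2\delta+\Delta\le7d$. By Theorem~\ref{T-spine},
\[
\hat D\le(1+\eta)(1+\eps_{k-1})D(v)\le D(v)+(2\eps_{k-1}+\eta)\cdot7d .
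\]
So the value returned is at most $d+4\eta d+7(2\eps_{k-1}+\eta)d$. Hence
$\eps_k\le14\eps_{k-1}+11\eta$. This gives $\eps_k+\eta\le14(\eps_{k-1}+\eta)$, and therefore
$\eps_k\le3\cdot14^k\eta$.

Let $\Lambda_k(M)$ be the size. There are $O(\log nM)$ scales. At each scale a vertex lies in
$O(h^2/\eta)$ graphs $H_{I,\ell}$, by Lemma~\ref{L-steady}(a). Hence
$\Lambda_0(M)=O(\eta^{-1}h\log^2nM)$ and
\[
\Lambda_k(M)\le h^{O(k/\eta)}\cdot\log(nM)\cdot\Lambda_{k-1}(7nM).
\]
The claimed size follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-single}]
Apply Theorem~\ref{T-keyed} with the single entry $(s,0,0)$ and $\eta=\eps/(3\cdot14^k)$. It remains
to bound the construction time. Charge each edge to its head and each entry to its vertex. Then one
step of the recursion multiplies the total number of vertices, edges and entries by at most the
factor by which it multiplies $\Lambda_k$ above. So all the keyed graphs together have size
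$O((n+m)\Lambda)$. On each of them we run Dijkstra's algorithm once per threshold, and make one pass
per scale, interval and level. After subdividing the edges there are $O(n+m)$ thresholds. The
logarithmic factors are absorbed in $\Lambda$.
\end{proof}

\section{Extension to roundtrip distances and SCCs}\label{S-round}

We now prove Theorem~\ref{T-round}. We use Theorem~\ref{T-single} only with $\eps=1/2$, also for
distances to a vertex and for distances from or to a set. Let $\Lambda=(\log nW)^{O_k(1)}$ be its
bound for graphs with $2n$ vertices. Every cycle of $G$ has positive length, even after the edges are
subdivided, so roundtrip distance is a metric. We may assume $r\le\lceil\log n\rceil$, and we put
$\beta=\lceil n^{1/r}\rceil$.

The first lemma is a version of anti-isolation for distances. It follows from the existence of short
labels.

\begin{lemma}\label{L-isolate}
Let $H$ be a graph with at most $n$ vertices and weights at most $W$, let $y$ be a vertex, $Y$ a set
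of vertices, and $\Delta>0$. Say that $y$ \emph{isolates} $u\in Y$ if some set $F$ of at most $k$
vertices has $\dist_{H\setminus F}(y,u)\le\Delta$ and $\dist_{H\setminus F}(y,u')>2\Delta$ for all
other $u'\in Y$. Then $y$ isolates at most $2\Lambda+2$ vertices of $Y$.
\end{lemma}
\begin{proof}
Suppose that $y$ isolates $u_1,\ldots,u_b$ by the sets $F_1,\ldots,F_b$. Given a $b\times n$ matrix
of zeros and ones, add $n$ new vertices $s_1,\ldots,s_n$ to $H$, with an edge $(u_i,s_j)$ of weight
zero whenever entry $(i,j)$ is one. Build the labels for the source $y$. When $F_i$ fails, the
estimate for $s_j$ is at most $3\Delta/2$ if the entry is one, and more than $2\Delta$ otherwise. So
the labels determine the matrix. There are at most $2^{2n(\Lambda+1)}$ assignments of labels, and
hence $bn\le2n(\Lambda+1)$.
\end{proof}

The root of a complete binary out-tree of depth $k$ isolates all $2^k$ leaves. So the same count
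shows that single source labels need $\Omega(2^k)$ bits when $2^{k+2}\le n$.

The second lemma supplies the terminals.

\begin{lemma}\label{L-robust}
There is an integer $q=O(kr\beta\log n)$ with the following property. Given $U\subseteq V$ and $R>0$,
one can find $U'\subseteq V$ with $|U'|\le|U|/2$ such that the following holds for
$G'=G\setminus U'$. For every set $F$ of at most $k$ vertices, at most $q$ vertices of
$U\setminus U'$ are \emph{damaged}, and any two undamaged $u,u'\in U\setminus U'$ with
$\rho_{G'}(u,u')\le R$ satisfy $\rho_{G\setminus F}(u,u')\le4rR$.
\end{lemma}
\begin{proof}
Put $\gamma=1/(3\beta)$. For a subgraph $G'$, let $B_{G'}(u,j)$ be the set of vertices $y$ with
$\rho_{G'}(u,y)\le jR$. Say that $F$ \emph{damages} a vertex $u\in U$ of $G'$ if $u\in F$, or if
\[
|B_{G'\setminus F}(u,j)|<(1-\gamma)\,|B_{G'}(u,j)|\quad\text{for some }0\le j<2r .
\]
Let $\tau=1+2r\gamma^{-1}\ln n$ and $q=\lceil2k\tau\rceil$. Start with $G'=G$. While some set of at
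most $k$ vertices damages more than $q$ vertices, delete it from $G'$. Let $U'$ be the set of all
deleted vertices. Balls never grow, and their sizes stay in $[1,n]$ until the center is deleted. So
each vertex of $U$ is damaged at most $\tau$ times. There are therefore at most
$|U|\tau/q\le|U|/(2k)$ rounds, and $|U'|\le|U|/2$.

Now let $G'$ be the final graph, write $B=B_{G'}$, and let $u,u'$ be as in the statement. Since
$\beta^r\ge n$, some even $j\le2r-2$ has $|B(u,j+2)|\le\beta|B(u,j)|$. We have
\[
B(u,j)\subseteq B(u',j+1)\subseteq B(u,j+2).
\]
When $F$ fails, the first ball loses at most $\gamma|B(u,j)|$ vertices, and the second loses at most
$\gamma\beta|B(u,j)|$. The sum is less than $|B(u,j)|$, so some vertex stays in both balls. Hence
$\rho_{G'\setminus F}(u,u')\le(2j+1)R\le4rR$.
\end{proof}

\subsection{The labels}

Number the vertices from $1$ to $n$, and call the first $\lceil(q+1)^2\log n\rceil$ primes
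\emph{small}. Any $q+1$ or fewer vertices have distinct residues modulo some small prime. Indeed, the
product of their pairwise differences is less than $n^{(q+1)^2}$, so it cannot be divisible by all
the small primes.

We carry out the following construction for each $\Delta=1,2,4,\ldots$ up to $4nW$. Let $U_0=V$. As
long as $U_i\neq\emptyset$, let $U_{i+1}$ be the set given by Lemma~\ref{L-robust} for $U=U_i$ and
$R=4r\Delta$, and let $G_i=G\setminus U_{i+1}$. There are $O(\log n)$ such levels $i$. Apply
Theorem~\ref{T-cover} to the metric $\rho_{G_i}$ and the radius $\Delta$. For each cluster $C$, call
the vertices of $U_i\cap C$ its \emph{terminals}. A \emph{class} is the set of terminals of $C$ with
a given residue modulo a given small prime. We build two kinds of labels.
\begin{itemize}
\item For each class $Y$, we build labels for the distances from $Y$ and to $Y$ in $G(C)$.
\item For each terminal $u$, let $C_u$ be the set of $y\in C$ that isolate $u$ within some class,
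either in $G(C)$ or in its reverse. If $u\in C_u$, we build labels for the distances from $u$ and to
$u$ in $G(C_u)$.
\end{itemize}
A vertex stores its labels in all the structures that contain it, with their names. So the decoder
can tell which failures lie in which structure.

From the labels of $y$ and $F$, the decoder computes a set of \emph{tokens} of $y$.
\begin{itemize}
\item It issues the token $(\Delta,i,C)$ if $y\in C$ and two conditions hold. For some small prime,
more than $q$ of its classes have an estimated distance at most $5\Delta$ from $y$. For some small
prime, more than $q$ of its classes have an estimated distance at most $5\Delta$ to $y$.
\item It issues the token $(\Delta,i,C,u)$ if $y,u\in C_u$ and both estimates between $y$ and $u$ in
$G(C_u)\setminus F$ are at most $2\Delta$.
\end{itemize}

\subsection{Proof of correctness}

\begin{lemma}\label{L-token1}
If $y$ and $y'$ share a token for $\Delta$, then $\rho_{G\setminus F}(y,y')\le52r^2\Delta$.
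\end{lemma}
\begin{proof}
A token of the second kind gives $\rho_{G\setminus F}(y,y')\le8\Delta$. Suppose that they share
$(\Delta,i,C)$. The classes of one prime are disjoint. So in $G\setminus F$ the vertex $y$ reaches
more than $q$ terminals of $C$ within distance $5\Delta$, and one of them, $u$, is undamaged.
Likewise some undamaged terminal $u'$ of $C$ reaches $y'$ within distance $5\Delta$. We have
$\rho_{G_i}(u,u')\le4r\Delta=R$, so Lemma~\ref{L-robust} gives
$\dist_{G\setminus F}(y,y')\le10\Delta+16r^2\Delta$. The same bound holds in the other direction.
\end{proof}

\begin{lemma}\label{L-token2}
If $\rho_{G\setminus F}(y,y')\le\Delta$, then $y$ and $y'$ share a token for $\Delta$.
\end{lemma}
\begin{proof}
Let $Z$ be a closed walk of length at most $\Delta$ through $y$ and $y'$ in $G\setminus F$. Let $i$
be the largest index such that $Z$ meets $U_i$, and pick $u\in Z\cap U_i$. Then $Z$ lies in $G_i$,
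inside the roundtrip ball of radius $\Delta$ around $u$. So it lies in a cluster $C$, and $u$ is a
terminal of $C$. Below, distances are measured in $G(C)\setminus F$.

Suppose first that some vertex of $Z$ reaches more than $q$ terminals within distance $2\Delta$, and
is also reached from more than $q$ terminals within distance $2\Delta$. Then every vertex of $Z$ has
both properties with $3\Delta$ in place of $2\Delta$. In each direction, some small prime puts $q+1$
of these terminals in different classes. The estimates for these classes are at most $4.5\Delta$. So
both $y$ and $y'$ receive the token $(\Delta,i,C)$.

Otherwise, for each vertex $z$ of $Z$, there is a direction in which at most $q$ terminals are within
distance $2\Delta$ of $z$. One of them is $u$, and it is within distance $\Delta$. Some small prime
separates these terminals, so $z$ isolates $u$ within its class. Hence all of $Z$, including $u$,
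lies in $C_u$. The distances in $G(C_u)\setminus F$ between $u$ and each of $y,y'$ are then at most
$\Delta$, and both receive the token $(\Delta,i,C,u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-round}]
For distinct vertices, find the least $\Delta$ for which they share a token and return
$52r^2\Delta$. Return $\infty$ if there is none. By Lemmas~\ref{L-token1} and~\ref{L-token2}, the
stretch is at most $104r^2$.

There are $O(\log nW)$ values of $\Delta$ and $O(\log n)$ levels. At each of them a vertex lies in
$O(r\beta)$ clusters. A cluster has $(q\log n)^{O(1)}$ classes, and by Lemma~\ref{L-isolate} a vertex
lies in $O(\Lambda)$ sets $C_u$ per class. So the label length and the query time are
$n^{c/r}(\log nW)^{O_k(1)}$ for an absolute constant $c$, also after the edges are subdivided.
Replacing $r$ by $\min\{\lceil c\rceil r,\lceil\log n\rceil\}$ gives the stated bounds. The sets
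$U_i$ and $C_u$ are found by trying all sets of at most $k$ failures, which gives the construction
time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C-scc}]
Use unit weights and $r=\lceil\log n\rceil$. By Lemmas~\ref{L-token1} and~\ref{L-token2}, two
surviving vertices are strongly connected in $G\setminus F$ if and only if they share a token. To
list the SCCs, compute the $\polylog(n)$ tokens of every surviving vertex, sort them, and merge the
vertices that have a token in common.
\end{proof}

\end{document}
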